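\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\ex{{\rm ex}}
\def\E{{\mathbb E}}
\def\cS{{\mathcal S}}

\title{The threshold in Simonovits' critical edge theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate the threshold $n_0(F)$ in Simonovits' theorem for every graph $F$ with a critical edge.
If $F$ has $m$ vertices, degeneracy $d$ and chromatic number $p+1$, then the Tur\'an graph is the only extremal graph
 for $n\geq 2^{O_p(d)}m$.
This is best possible, and it determines $\log n_0(F)$ up to a factor depending only on $p$.

The same method shows that a $d$-degenerate graph $F$ on $m$ vertices has Ramsey number at most $2^{O(\chi(F)d)}m$.
This reduces the constant in Lee's solution of the Burr--Erd\H os conjecture from doubly to singly exponential.
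\end{abstract}

\section{Introduction, thresholds for exact Tur\'an numbers}

For a graph $F$, let $\ex(n;F)$ be the largest number of edges in an $n$-vertex graph having no subgraph isomorphic to $F$.
The graphs attaining this number are called \emph{extremal}.
Write $T_{n,p}$ for the complete $p$-partite graph on $n$ vertices whose class sizes differ by at most one.
Tur\'an~\cite{Turan} proved that it is the only extremal graph for $K_{p+1}$, whatever the value of $n$.

An edge of $F$ is \emph{critical} if its deletion lowers the chromatic number.
Simonovits~\cite{Sim68,Sim74} showed that Tur\'an's conclusion holds for every $F$ with $\chi(F)=p+1\geq 3$ and a critical edge,
 provided that $n$ is large.
Let $n_0(F)$ be the least integer such that $T_{n,p}$ is the only extremal graph for all $n\geq n_0(F)$.

F\"uredi and Gunderson~\cite{FG} proved that $n_0(C_{2k+1})=4k$ for $k\geq 2$,
 and they pointed out that they knew the threshold in no other non-trivial case.
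Linear bounds are available for some special graphs, such as wheels of even order (Dzido~\cite{Dzido}) and books.
For the latter, Edwards and, independently, Khad\v ziivanov and Nikiforov showed that a graph with more than $n^2/4$ edges
 has an edge in at least $n/6$ triangles, see~\cite{BNbooks}.
For an arbitrary $F$ the best estimate we know of comes from Nikiforov~\cite{Nik}.
He found, in every graph with more than $e(T_{n,p})$ edges, a complete $p$-partite graph with classes of logarithmic size
 and one additional edge.
The resulting bound is exponential in the order of $F$.

A graph is \emph{$d$-degenerate} if its vertices can be listed so that each has at most $d$ earlier neighbors.
The least such $d$ is its \emph{degeneracy}; it is also the largest minimum degree of a subgraph.
Alon, Krivelevich and Sudakov~\cite{AKS} embedded $d$-degenerate bipartite graphs on $m$ vertices into dense graphs
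 of order $(2^dm)^{O(1)}$.
Lee~\cite{Lee} showed that order $2^{O(d)}m$ suffices when $m\geq 2^{cd^2}$, for a suitable constant $c$.
Together with the theorem on books, their arguments give corresponding bounds on $n_0(F)$ for $p=2$.
Fox, Sankar, Simkin, Tidor and Zhou~\cite{FSSTZ} extended Lee's method to hypergraphs.
Applied to the $p$-cliques of a dense graph, that extension leads to bounds linear in $m$ for fixed $p$ and $d$.
For $p\geq 3$, however, a general hypergraph result cannot give an exponent linear in $d$.
Indeed, a random $p$-uniform hypergraph on $2^{\Omega(d^{p-1})}$ vertices has no complete $p$-partite subhypergraph with classes of size $d$.

\section{The result, critical graphs of given degeneracy}\label{S:result}

Our aim is to show that the order and the degeneracy of $F$ govern $n_0(F)$ in all cases.
In this section, until we turn to Ramsey numbers, $F$ has $m$ vertices, degeneracy $d$, chromatic number $p+1\geq 3$ and a critical edge.
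Thus $p\leq d<m$.
In view of Tur\'an's theorem we assume that $F\neq K_{p+1}$, so $m\geq p+2$.

We begin with two kinds of $F$-free graphs having more edges than $T_{n,p}$.
The first is $K_{m-1}$, which shows that $n_0(F)\geq m$.

The second is a uniformly random graph with $n\geq 4p$ vertices and exactly $e(T_{n,p})+1$ edges.
Its edges form at most a $1-1/p+2/n\leq 1-1/(2p)$ fraction of all pairs,
 so any $j$ given pairs are all edges with probability at most $e^{-j/(2p)}$.
Take a subgraph of $F$ with minimum degree $d$ and, say, $k$ vertices.
The expected number of its copies is at most $(ne^{-d/(4p)})^k$, which is less than $1$ for $n<e^{d/(4p)}$.
Hence $n_0(F)\geq e^{d/(4p)}$ whenever $e^{d/(4p)}>4p$.
Otherwise $e^{d/(4p)}\leq m$, as one sees by considering $d\geq 4p$ and $d<4p$ separately.
So in all cases
\begin{equation}\label{eq:lower}
 n_0(F)\geq \max\{m,\ e^{d/(4p)}\}.
\end{equation}

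For some graphs these two lower bounds multiply.
Let $d\geq p$ and $m\geq 2d$.
Take a complete $p$-partite graph on $m$ vertices whose last class has $m-d$ vertices and whose first class has at least two,
 and add an edge inside the first class.
The resulting graph $F_{d,m}$ has degeneracy $d$, chromatic number $p+1$ and a critical edge, and it contains $K_{d,m-d}$.
The expected number of copies of $K_{d,m-d}$ in our random graph is at most
$$
 n^d\left(\frac{en}{m-d}\,e^{-d/(2p)}\right)^{m-d}.
$$
For $n=\lceil e^{d/(2p)}m/3\rceil$ this tends to $0$ as $m\to\infty$. Therefore
\begin{equation}\label{eq:lower2}
 n_0(F_{d,m})> \tfrac13\, e^{d/(2p)}m \quad\text{for all large } m.
\end{equation}

\begin{theorem}\label{th:main}
Let $F$ be a graph with $m$ vertices, degeneracy $d$, chromatic number $p+1\geq 3$ and a critical edge. If
$$
 n\geq 2^{2100p^6d}\,m,
$$
then $\ex(n;F)=e(T_{n,p})$, and $T_{n,p}$ is the only extremal graph.
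\end{theorem}

No relation between $m$ and $d$ is assumed.
Combining the theorem with~\eqref{eq:lower} we obtain
$$
 \log n_0(F)=\Theta_p(d+\log m)
$$
for every such $F\neq K_{p+1}$.
In particular, for fixed $p$ the threshold is polynomial in $m$ if and only if $d=O(\log m)$.
It is linear in $m$ for every class of bounded degeneracy, for instance for planar graphs.
By~\eqref{eq:lower2} the bound is best possible apart from the factor depending on $p$ in the exponent.
We have not determined that factor, and $p^6$ is unlikely to be the truth.

Our main lemma also applies to Ramsey numbers.
Let $R_q(F)$ be the least $n$ such that every $q$-coloring of the edges of $K_n$ contains a monochromatic $F$.
Burr and Erd\H os~\cite{BE} conjectured that $R_2(F)=O_d(m)$ for $d$-degenerate graphs on $m$ vertices.
Lee~\cite{Lee} proved this by showing that $R_2(F)\leq 2^{d2^{cp}}m$ if $F$ is also $p$-colorable and $m\geq 2^{d^22^{cp}}$.
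Since $p$ can be as large as $d+1$, this is doubly exponential in $d$.

\begin{theorem}\label{th:ramsey}
Let $p,q\geq 2$ and $d\geq 1$. Every $d$-degenerate $p$-colorable graph $F$ on $m$ vertices satisfies
$$
 R_q(F)\leq (2q)^{70qpd}\,m.
$$
In particular, $R_2(F)\leq 2^{O(d^2)}m$ for every $d$-degenerate graph $F$.
\end{theorem}

Fox and Sudakov~\cite{FSdensity} proved a bound of this form with the maximum degree in place of $d$.

\section{A lemma on embedding degenerate graphs}\label{S:embed}

Two sets or sequences of vertices are \emph{joined} if every member of one is adjacent to every member of the other.
Sequences may have repeated entries.
A \emph{$(p,t)$-frame} in a graph $G$ is a tuple $S=(S_1,\dots,S_p;z)$, where $S_1,\dots,S_p$ are pairwise joined sequences
 of $t$ vertices each and $z$ is an arbitrary label, which may be omitted.
Let $S_{-i}$ be the tuple obtained by deleting $S_i$.
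For a family $\cS$ of frames put $\cS_{-i}=\{S_{-i}:S\in\cS\}$.

\begin{lemma}\label{le:embed}
Let $p\geq 2$, $d\geq 1$ and $0<\rho\leq 1$.
Let $\cS$ be a finite non-empty family of $(p,2d)$-frames in an $n$-vertex graph $G$ such that
$$
 |\cS|\geq(\rho n)^{2d}\,|\cS_{-i}|\quad\text{for } i=1,\dots,p.
$$
Let $F$ be a $d$-degenerate graph on $m\geq1$ vertices, properly colored with $1,\dots,p$.
If $n\geq(64pd/\rho)^4m$, then $F$ has an embedding into $G$ which takes each vertex of color $i$
 to an entry of the $i$-th sequence of some frame in $\cS$.
\end{lemma}

The proof is a form of dependent random choice, for which see the survey~\cite{FSdrc}.
The notion of defect, the random greedy embedding and its analysis by the Cauchy--Schwarz inequality are due to Lee~\cite{Lee}.
We depart from his argument in two places.
First, we choose the test vertices for all colors at once, as one frame; the simultaneous pruning in~\cite{FSSTZ} is a related idea.
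Second, we control collisions by an exponential moment, so we need not partition $F$ and $G$ into layers.
The first change removes the exponential loss in $p$, and the second removes the lower bound on $m$.

\medskip
\noindent{\bf Proof} of Lemma~\ref{le:embed}:\enskip
Put $\theta=\rho^2n/(8p)$.
The assumption on $n$ gives $\theta\geq 64m$ and $\theta\geq 1024d^2\sqrt n$.
Since $(\ln n)^2\leq 2.2\sqrt n$, we have
\begin{equation}\label{eq:theta}
 \sqrt\theta\geq 20d\ln n.
\end{equation}

\smallskip
\noindent\emph{Choosing a frame.}
For $S\in\cS$, let $A_i$ be the set of all entries of the sequences $S_i'$, where $S'$ runs over the frames in $\cS$ with $S'_{-i}=S_{-i}$.
Then $A_i$ depends only on $S_{-i}$, it contains the entries of $S_i$, and it is joined to $S_k$ for every $k\neq i$.
Put $B_i=\bigcup_{k\neq i}A_k$, so $B_i$ is joined to $S_i$.

For $0\leq j\leq d$ and $Q\in B_i^j$, let $\Gamma_i(Q)$ be the set of vertices of $A_i$ adjacent to all entries of $Q$.
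This set contains the entries of $S_i$, and it is determined by $S_{-i}$ and $Q$.
Define the \emph{defect} of $Q$ by
$$
 w_i(Q)=\begin{cases}\theta/|\Gamma_i(Q)| &\text{if } |\Gamma_i(Q)|<\theta,\\ 0&\text{otherwise.}\end{cases}
$$
Fix $S_{-i}$ and a sequence $Q$ of $j$ vertices of $G$.
At most $|\Gamma_i(Q)|^{2d}$ choices of $S_i$ give a frame $S\in\cS$ for which $Q\in B_i^j$.
Consequently
$$
 \sum_{S\in\cS}\ \sum_{Q\in B_i^j}w_i(Q)^{2d}\leq|\cS_{-i}|\,n^j\theta^{2d}\leq|\cS|\,n^j\left(\frac{\theta}{\rho n}\right)^{2d}.
$$
So the average over $S\in\cS$ of $\sum_{i=1}^p\sum_{j=0}^d(2/\theta)^j\sum_{Q\in B_i^j}w_i(Q)^{2d}$ is at most
$$
 2p\left(\frac{2n}{\theta}\right)^d\left(\frac{\theta}{\rho n}\right)^{2d}=2p\,(4p)^{-d}\leq\frac12.
$$
We can therefore fix a frame $S$ such that
\begin{equation}\label{eq:defect}
 \sum_{Q\in B_i^j}w_i(Q)^{2d}\leq\frac12\left(\frac\theta2\right)^j\quad\text{for all } 1\leq i\leq p \text{ and } 0\leq j\leq d.
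\end{equation}
In particular, every defect is at most $\sqrt\theta$. Hence
\begin{equation}\label{eq:min}
 |\Gamma_i(Q)|\geq\sqrt\theta\quad\text{for all } i \text{ and } Q.
\end{equation}

\smallskip
\noindent\emph{The embedding.}
List the vertices of $F$ as $x_1,\dots,x_m$ so that each has at most $d$ earlier neighbors.
We embed them in this order, sending the vertices of color $i$ into $A_i$.
Step $k$ is \emph{reached} if the images $\psi(x_1),\dots,\psi(x_{k-1})$ have been chosen.
In that case let $i$ be the color of $x_k$, and let $Q_k$ be the sequence of the images of its earlier neighbors.
The coloring is proper, so the entries of $Q_k$ lie in $B_i$.
Put
$$
 D_k=w_i(Q_k),\qquad a_k=\max\{1,D_k\}.
$$
We stop if

\smallskip
(i) $a_1+\dots+a_k>\theta/16$, or

(ii) more than half of the vertices of $\Gamma_i(Q_k)$ have already been used.
\smallskip

\noindent
Otherwise we choose $\psi(x_k)$ uniformly among the unused vertices of $\Gamma_i(Q_k)$.
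If step $k$ is not reached, put $a_k=D_k=0$.
Note that $a_k$ is determined by the history before step $k$.
Given this history, for every vertex $v$ we have
\begin{equation}\label{eq:spread}
 \Pr(\psi(x_k)=v)\leq 2a_k/\theta,
\end{equation}
because $|\Gamma_i(Q_k)|\geq\theta/a_k$ when the step is reached.
It suffices to show that with positive probability we never stop.

We claim that
\begin{equation}\label{eq:moment}
 \E\,a_k^d\leq 2\quad\text{for every } k.
\end{equation}
Use induction on $k$.
Let $x_{k_1},\dots,x_{k_j}$, where $k_1<\dots<k_j$, be the earlier neighbors of $x_k$, and put
 $P=\prod_{b=1}^j(2a_{k_b}/\theta)$.
If step $k$ is reached, then $P>0$.
Below, quotients $0/0$ are read as $0$.
For a fixed sequence $Q=(v_1,\dots,v_j)$ we have
$$
 \E\prod_{b=1}^j\frac{{\bf 1}[\psi(x_{k_b})=v_b]}{2a_{k_b}/\theta}\leq 1.
$$
Indeed, by~\eqref{eq:spread} the last factor has conditional expectation at most $1$ given the history before step $k_j$,
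 and this history determines the other factors.
So we can remove the factors one at a time.
Multiplying by $w_i(Q)^{2d}$, summing over $Q\in B_i^j$ and using~\eqref{eq:defect}, we get
$$
 \E\,(D_k^{2d}/P)\leq\tfrac12(\theta/2)^j.
$$
Each $a_{k_b}$ is either $0$ or at least $1$, and $j\leq d$.
For $j\geq1$ the inequality between the arithmetic and geometric means thus gives $\prod_ba_{k_b}\leq\frac1j\sum_ba_{k_b}^d$.
By induction $\E P\leq 2(2/\theta)^j$, and this is also true for $j=0$.
The Cauchy--Schwarz inequality now yields
$$
 (\E\,D_k^d)^2\leq\E\,(D_k^{2d}/P)\cdot\E P\leq 1.
$$
Since $a_k^d\leq 1+D_k^d$, this proves~\eqref{eq:moment}.

It follows that $\E\sum_ka_k\leq 2m$.
By Markov's inequality, the probability that we stop because of (i) is at most $32m/\theta\leq 1/2$.

To deal with (ii), fix one of the sets $\Gamma=\Gamma_i(Q)$, and let $Y$ be the number of its vertices used during the whole process.
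Let $\pi_k$ be the conditional probability that $x_k$ is sent into $\Gamma$, given the history before step $k$.
Then $\pi_k=0$ if we stop at or before step $k$, and $\pi_k\leq 2a_k|\Gamma|/\theta$ by~\eqref{eq:spread}.
Rule (i) therefore ensures that $\sum_k\pi_k\leq|\Gamma|/8$.
As $(1+\pi_k)e^{-\pi_k}\leq1$, successive conditioning gives $\E\,(2^Ye^{-\sum_k\pi_k})\leq 1$.
Using~\eqref{eq:min} and~\eqref{eq:theta} we obtain
$$
 \Pr(Y>|\Gamma|/2)\leq 2^{-|\Gamma|/2}e^{|\Gamma|/8}\leq e^{-|\Gamma|/5}\leq n^{-4d}.
$$
There are at most $2pn^d$ sets $\Gamma$.
So the probability that we stop because of (ii) is at most $2pn^{-3d}<1/2$.
With positive probability, then, all of $F$ is embedded.
\qed

\section{A lemma on graphs with at least $e(T_{n,p})$ edges}\label{S:frames}

\begin{lemma}\label{le:frames}
Let $p\geq2$, $t\geq 1$, $N=2^{128p^5t}$ and $n\geq N^2$.
Let $G\neq T_{n,p}$ be an $n$-vertex graph with at least $e(T_{n,p})$ edges.
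Then there are an edge $uv$ and at least $(n/N^2)^{pt}$ unlabeled $(p,t)$-frames $(S_1,\dots,S_p)$ in $G-\{u,v\}$
 such that $S_2,\dots,S_p$ are joined to $\{u,v\}$.
\end{lemma}

We select the edge $uv$ by a counting argument like the one Bollob\'as and Nikiforov~\cite{BNjoints} used to find an edge in many cliques.
The classes are added by the pigeonhole step of Erd\H os and Stone~\cite{ES}, see also~\cite{BES}.
The frames are then counted by sampling, as in Erd\H os and Simonovits~\cite{ESsuper}.

We also need Hoeffding's inequality~\cite{Hoeffding}, in the following form.
If a subset has relative size $\alpha$ in a finite set, then a uniformly random $k$-element subset contains more than $(\alpha+\delta)k$
 of its elements with probability at most $e^{-2\delta^2k}$.
In this section every vertex is counted among its own non-neighbors.

\medskip
\noindent{\bf Proof} of Lemma~\ref{le:frames}:\enskip
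Put $\eta=1/(16p^4)$.
As long as the current graph, of order $j$ say, has a vertex of degree less than $(1-1/p-\eta)j$, delete such a vertex.
We have $e(T_{j,p})-e(T_{j-1,p})=\lfloor(1-1/p)j\rfloor$.
So for $j\geq\eta n$ a deletion increases the surplus of edges over the Tur\'an graph of the current order
 by more than $\eta j-1\geq\eta j/2$.
If we arrived at order $k=\lceil\eta n\rceil$, the surplus would be at least $\eta n^2/8$.
This is impossible, since $k^2/2\leq2\eta^2n^2<\eta n^2/8$.

We therefore end with a graph $G'$ of order $n'\geq\eta n$ in which every vertex has at most
$$
 D=(1/p+\eta)n'
$$
non-neighbors.
Either $G'=G$ or $e(G')>e(T_{n',p})$.
In both cases Tur\'an's theorem gives a $K_{p+1}$ in $G'$.

\smallskip
\noindent\emph{The edge.}
Enlarge the non-neighborhoods in $G'$ of the vertices of this clique to sets $M_0,\dots,M_p\subseteq V(G')$ of size $\lfloor D\rfloor\geq n'/p$.
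Then
$$
 \sum_{a<b}|M_a\cap M_b|\geq\sum_a|M_a|-n'\geq n'/p,
$$
so two of these sets share at least $n'/p^3$ vertices.
Let $u,v$ be the corresponding vertices of the clique, let $W$ be their common neighborhood in $G'$, and put $V'=V(G')\setminus\{u,v\}$.
We have $|W|\geq n'-2D+n'/p^3$, and hence
$$
 |W|-(p-2)D\geq n'/p^3-p\eta n'\geq n'/(2p^3).
$$
In particular $|W|\geq n/(32p^7)\geq N$, and
\begin{equation}\label{eq:WV}
 (p-2)D\leq\Big(1-\frac1{2p^3}\Big)|W|,\qquad (p-1)D\leq\Big(1-\frac1{2p}\Big)|V'|,
\end{equation}
where the second inequality follows directly from the definition of $D$.

\smallskip
\noindent\emph{The sample.}
Choose $N$-element sets $X\subseteq W$ and $Y\subseteq V'$ uniformly and independently.
For a set $Z$, write $h_Z(x)$ for the number of non-neighbors of $x$ in $Z$.
Condition on a given vertex $x$ belonging to $X$.
Apply Hoeffding's inequality with $\delta=1/(8p^4)$ to the other $N-1$ vertices of $X$, and to $Y$.
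Except with probability at most $2e^{-(N-1)/(32p^8)}<1/(2N)$, we get
$$
 h_X(x)\leq\Big(\frac D{|W|}+\frac1{4p^4}\Big)N\quad\text{and}\quad h_Y(x)\leq\Big(\frac D{|V'|}+\frac1{4p^4}\Big)N.
$$
By~\eqref{eq:WV}, with probability at least $1/2$ all $x\in X$ satisfy
\begin{equation}\label{eq:sample}
 (p-2)h_X(x)\leq\Big(1-\frac1{4p^3}\Big)N,\qquad(p-1)h_Y(x)\leq\Big(1-\frac1{4p}\Big)N.
\end{equation}
We show that, whenever this happens, there is a frame with distinct entries having $S_1$ in $Y$ and $S_2,\dots,S_p$ in $X$.

Put $L=64p^4t$, so that $N=2^{2pL}$.
We shall use the following observation twice.

\smallskip
$(*)$ \emph{Let $0\leq k<p$ and $1/(4p^3)\leq\sigma\leq1$, and let $Z$ be a set of $N$ vertices.
Let $U_1,\dots,U_k$ be non-empty sets of at most $L$ vertices each, all of whose members $x$ satisfy $k\,h_Z(x)\leq(1-\sigma)N$.
Then some $L$-element subset of $Z$ is joined to subsets $U_i'\subseteq U_i$ with $\prod_i|U_i'|/|U_i|\geq\sigma/2$.}
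\smallskip

To see this, let $f_i(y)$ be the fraction of $U_i$ not adjacent to $y$.
The average of $\sum_if_i(y)$ over $y\in Z$ is at most $1-\sigma$.
So at least $\sigma N/2$ vertices $y\in Z$ satisfy $\sum_if_i(y)\leq1-\sigma/2$, and for these $\prod_i(1-f_i(y))\geq\sigma/2$.
Since $\sigma N/2\geq L2^{kL}$, some $L$ of them have the same neighbors in $U_1\cup\dots\cup U_k$.
This proves $(*)$.

By~\eqref{eq:sample} any $p-2$ or fewer vertices of $X$ have a common neighbor in $X$, so $X$ contains a $K_{p-1}$.
Among all systems of pairwise joined sets $U_2,\dots,U_p\subseteq X$ with $1\leq|U_i|\leq L$,
 choose one maximizing the product of the sizes.
Discard any one set $U_i$ and apply $(*)$ to the others, with $Z=X$ and $\sigma=1/(4p^3)$.
We obtain a new system whose product is at least $L/(8p^3|U_i|)$ times the old one.
Maximality gives
$$
 |U_i|\geq L/(8p^3)=8pt\quad\text{for } i=2,\dots,p.
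$$
Now apply $(*)$ to $U_2,\dots,U_p$, with $Z=Y$ and $\sigma=1/(4p)$.
It gives $L\geq t$ vertices of $Y$ joined to subsets $U_i'$ of size at least $|U_i|/(8p)\geq t$.
These sets contain the required frame.

Finally, consider a fixed frame with distinct entries having $S_1$ in $V'$ and $S_2,\dots,S_p$ in $W$.
The probability that $S_1$ lies in $Y$ and $S_2,\dots,S_p$ lie in $X$ is at most $(N/|W|)^{pt}$.
So the number of such frames is at least
$$
 \frac12\left(\frac{|W|}N\right)^{pt}\geq\left(\frac{n}{64p^7N}\right)^{pt}\geq\left(\frac n{N^2}\right)^{pt}.
$$
This completes the proof.
\qed

\section{The proof of Theorem~\ref{th:main}}

The graph $T_{n,p}$ is $F$-free.
Let $G$ be any other $n$-vertex graph with at least $e(T_{n,p})$ edges.
We have to find a copy of $F$ in $G$.

Let $xy$ be a critical edge of $F$, and properly color $F-xy$ with $1,\dots,p$.
Since $\chi(F)=p+1$, the vertices $x$ and $y$ get the same color, say $1$.
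All their neighbors in $F'=F-\{x,y\}$ then have colors from $\{2,\dots,p\}$.

Apply Lemma~\ref{le:frames} with $t=2d$, so $N=2^{256p^5d}$ and $n\geq N^2$.
We obtain an edge $uv$ and a family $\cS$ of $(p,2d)$-frames in $G-\{u,v\}$.
Put $\rho=N^{-2p}=2^{-512p^6d}$.
Trivially $|\cS_{-i}|\leq n^{2d(p-1)}$, so
$$
 |\cS|\geq(n/N^2)^{2dp}=(\rho n)^{2d}\,n^{2d(p-1)}\geq(\rho(n-2))^{2d}\,|\cS_{-i}|
$$
for every $i$. Moreover,
$$
 (64pd/\rho)^4\,m=(64pd)^4\,2^{2048p^6d}\,m\leq n-2.
$$
Lemma~\ref{le:embed} therefore embeds $F'$ into $G-\{u,v\}$ in such a way that
 all vertices of colors $2,\dots,p$ go to common neighbors of $u$ and $v$.
Sending $x$ to $u$ and $y$ to $v$ completes a copy of $F$.
\qed

\section{The proof of Theorem~\ref{th:ramsey}}

Let $n\geq(2q)^{70qpd}m$, and color the edges of $K_n$ with $1,\dots,q$. Put
$$
 t=2d,\qquad s=2qpt,\qquad\Lambda=(2q)^{4ts}.
$$
We follow the familiar argument of passing to majority neighborhoods, but add $t$ vertices at a time and count all the outcomes.

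For ${\bf k}=(k_1,\dots,k_q)\in\{0,\dots,p\}^q$ write $|{\bf k}|=\sum_ck_c$.
A \emph{${\bf k}$-system} consists of $k_c$ numbered sequences of $t$ vertices for each color $c$,
 such that any two sequences belonging to the same color $c$ are joined in color $c$.
Its \emph{reservoir} is the set of vertices which, for every $c$, are joined in color $c$ to all the sequences belonging to $c$.
Choose $|{\bf k}|$ sequences independently and uniformly.
Let $\xi=|R|/n$ if they form a ${\bf k}$-system with reservoir $R$, and let $\xi=0$ if they do not form a ${\bf k}$-system.
Put $\Phi({\bf k})=\E\,\xi^s$.

Fix ${\bf k}$ maximizing $\Phi({\bf k})\Lambda^{|{\bf k}|}$.
As $\Phi({\bf 0})=1$, we have $\Phi({\bf k})\geq\Lambda^{-qp}$, and so
\begin{equation}\label{eq:Phi}
 \Phi({\bf k})^{1/s}\geq\Lambda^{-1/(2t)}=(2q)^{-2s}\geq2/n.
\end{equation}

We claim that $k_c=p$ for some $c$. Suppose not.
In any reservoir $R$ with $|R|\geq2$, some color $c$ occupies at least $|R|^2/(2q)$ ordered pairs.
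By two applications of convexity, $R$ then contains at least $(2q)^{-ts}|R|^{t+s}$ pairs consisting of a $t$-sequence
 and an $s$-sequence which are joined in color $c$.
The $t$-sequence extends the given system to a $({\bf k}+{\bf e}_c)$-system, where ${\bf e}_c$ is the $c$-th unit vector,
 and the $s$-sequence lies in the new reservoir.
Using Jensen's inequality and~\eqref{eq:Phi} we get
\begin{align*}
 \sum_{c=1}^q\Phi({\bf k}+{\bf e}_c)&\geq(2q)^{-ts}\big(\E\,\xi^{s+t}-n^{-s-t}\big)
   \geq\tfrac12(2q)^{-ts}\,\Phi({\bf k})^{1+t/s}\\
  &\geq\tfrac12(2q)^{-3ts}\,\Phi({\bf k})>q\,\Phi({\bf k})/\Lambda.
\end{align*}
Thus $\Lambda\Phi({\bf k}+{\bf e}_c)>\Phi({\bf k})$ for some $c$, contrary to the choice of ${\bf k}$.
This proves the claim.

Fix $c$ with $k_c=p$.
Let $\cS$ be the family of all pairs consisting of a ${\bf k}$-system and an $s$-sequence from its reservoir.
We regard each pair as a $(p,t)$-frame in the graph of color $c$:
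 the sequences belonging to $c$ are $S_1,\dots,S_p$, and everything else forms the label.
Then $|\cS|=\Phi({\bf k})\,n^{t|{\bf k}|+s}>0$.
Deleting $S_i$ leaves a $({\bf k}-{\bf e}_c)$-system together with an $s$-sequence from its reservoir.
So, again by the choice of ${\bf k}$,
$$
 |\cS_{-i}|\leq\Phi({\bf k}-{\bf e}_c)\,n^{t|{\bf k}|-t+s}\leq\Lambda n^{-t}|\cS|.
$$
The hypothesis of Lemma~\ref{le:embed} on $\cS$ therefore holds with $\rho=\Lambda^{-1/t}=(2q)^{-16qpd}$.
Since $64pd\leq(2q)^{qpd}$, we also have $(64pd/\rho)^4m\leq(2q)^{68qpd}m\leq n$.
The lemma gives a copy of $F$ in color $c$.
The last assertion of the theorem follows because every $d$-degenerate graph is $(d+1)$-colorable.
\qed

\end{document}
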